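\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\real}{\mathbb{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\kk}{\langle k\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\def\qed{\hfill\hbox{\vrule width 6pt height 6pt depth 0pt}\medskip}

\title{Chaotic Dynamics of an Electrified Falling Film:\\
the Nonlocal Kuramoto-Sivashinsky\\ and the Navier-Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

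\begin{document}
\maketitle

\noindent{\bf Running Head}: Chaos in an Electrified Falling Film

\begin{abstract}
The nonlocal Kuramoto-Sivashinsky equation is a model for a viscous film flowing down an inclined plane in an electric field. We prove that the film itself can be chaotic. For every inclination between horizontal and vertical, every sufficiently small Reynolds number and every sufficiently long period, there is an open set of surface tensions and field strengths for which the free-surface Navier-Stokes equations have a compact invariant set of positive topological entropy. The only driving forces are gravity and a static field that is uniform at infinity. The waves occur in weak and strong bursts, whose order can be prescribed for all time, provided that no two weak bursts are adjacent. We prove the same for the model equation with weak dispersion, below the critical Reynolds number. No computer assistance is used.
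\end{abstract}

\noindent{\bf Key words}: nonlocal Kuramoto-Sivashinsky equation, Navier-Stokes equations, free surface, electrohydrodynamics, topological entropy.

\section{Introduction}

Long waves of small amplitude on a conducting liquid film, which runs down an inclined plane under a normal electric field, are modelled by
\begin{equation}\label{ks}
u_t+u_{xxxx}\pm u_{xx}+uu_x+\alpha H(u_{xxx})+\delta u_{xxx}=0 .
\end{equation}
Here $H$ is the Hilbert transform, with symbol $-i\,\mathrm{sgn}\,k$, the coefficient $\alpha\ge0$ measures the field, and $\delta$ measures dispersion. The sign is $+$ above the critical Reynolds number and $-$ below it. The model is due to Gonz\'alez and Castellanos \cite{GC}; see also \cite{TP1,TP3,TPP}.

Duan and Ervin \cite{DE} constructed the attractor of (\ref{ks}), with the plus sign and $\delta=0$, and estimated its dimension. Further bounds are in \cite{TP2}, and, for $\alpha=0$, in \cite{GJO,IKX}. Such estimates limit the complexity of the motion from above. The interest of the equation lies in the chaos seen in computations \cite{TP1,TPP}, and in the expectation that this chaos belongs to the fluid and is not a product of the approximation.

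Little has been proved in that direction. Wilczak and Zgliczy\'nski \cite{WZ} established, with computer assistance, symbolic dynamics for odd solutions of the usual Kuramoto-Sivashinsky equation. The film does not have the symmetry that preserves odd solutions, so their result does not pass to it. For the Navier-Stokes film without a field, the known results include stability of the flat state \cite{NTW}, bifurcation of periodic waves \cite{NTY} and error estimates for long-wave models \cite{UI}. We know of no proof that a falling film, with or without a field, has chaotic motions. In this paper we give one.

We use the nondimensional equations of \cite{TP1,TPP}. The plane $y=0$ makes an angle $\theta$ with the horizontal. The liquid fills $\Omega(t)=\{0<y<1+h(x,t)\}$, where $h$ is periodic in $x$ with mean zero. Its velocity and pressure are periodic and satisfy
\begin{equation}\label{ns}
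R(\bu_t+\bu\cdot\nabla\bu)=\mathrm{div}\,\mathbf T+2(1,-\cot\theta),\qquad
\mathrm{div}\,\bu=0,\qquad \bu|_{y=0}=0,
\end{equation}
where $\mathbf T=-pI+\nabla\bu+\nabla\bu^T$. On the surface, with outward normal $\mathbf n$,
\begin{equation}\label{bc}
h_t+u_1h_x=u_2,\qquad
\mathbf T\mathbf n=\Big[S\,\p_x\frac{h_x}{\sqrt{1+h_x^2}}+W(|\mathbf E|^2-1)\Big]\mathbf n .
\end{equation}
The liquid is a perfect conductor. Above it the field is $\mathbf E=-\nabla V$, where
\begin{equation}\label{el}
\Delta V=0,\qquad V|_{y=1+h}=0,\qquad \mathbf E\to(0,1)\ \mbox{ as } y\to\infty .
\end{equation}
The parameters are the Reynolds number $R$, the inverse capillary number $S$ and the electric Weber number $W$. The flat film is $h=0$, $\bu=(U(y),0)$, with $U=2y-y^2$. Without a field its critical Reynolds number is $\frac54\cot\theta$ \cite{Ben}.

Let $I_0=[\frac12,\frac78]$ and $I_1=[\frac98,\frac74]$. We call a sequence $s\in\{0,1\}^{\mathbb Z}$ {\em admissible} if it has no two adjacent zeros. We write $h_n(t)$ for the Fourier coefficients of $h$.

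\begin{definition}\label{def}
A problem for a periodic profile $h$ is {\em chaotic with amplitude $\kappa$ and rate $\nu$} if to every admissible $s$ there corresponds a classical solution, defined for all $t\in\real$ and with $|h|\le C_0\kappa$, such that the following hold. Here $C_0$ is an absolute constant, fixed by the proofs below.
\begin{enumerate}
\item[(i)] There are times $t_m$, with $t_0=0$ and $1\le\nu(t_{m+1}-t_m)\le C_0$, at which $|h_1(t_m)|\in\kappa I_{s_m}$.
\item[(ii)] If $s_m\ne s'_m$ for some $1\le m\le M$, then at some time $t\in[0,C_0(M+1)/\nu]$ the corresponding profiles satisfy
\[
\inf_{x_0}\,\sup_x|h(x,t)-h'(x+x_0,t)|\ge\kappa/C_0 .
\]
\item[(iii)] The time translates of these solutions have compact closure, in the topology of locally uniform convergence, and the closure consists of classical solutions.
\end{enumerate}
\end{definition}

There are at least $\big(\frac{1+\sqrt5}2\big)^M$ admissible words of length $M$. By (ii), the flow on the compact invariant set in (iii) therefore has topological entropy at least $C_0^{-1}\nu\log\frac{1+\sqrt5}2$. This remains true when profiles that differ by a translation are identified.

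\begin{theorem}\label{main}
Let $0<\theta<\pi/2$. There are $R_0,\e_0>0$ with the following property. If $0\le R\le R_0$ and $0<\e<\e_0$, then for a nonempty open set of $(S,W)$ the problem (\ref{ns})--(\ref{el}) with period $2\pi/\e$ is chaotic, with amplitude of order $\e^2$ and rate of order $\e^3$. On this set
\[
\e^2S=\cot\theta-\tfrac45R+O(\e),\qquad \e W=\tfrac32\big(\cot\theta-\tfrac45R\big)+O(\e).
\]
\end{theorem}

The orders $S\sim\e^{-2}$ and $W\sim\e^{-1}$ are those used to derive (\ref{ks}). The corresponding statement for the model is as follows.

\begin{theorem}\label{model}
For every sufficiently small $\delta>0$ there is a nonempty open set of $(\alpha,l)$, within $O(\delta)$ of $(3/\sqrt2,\,2\sqrt2\,\pi)$, for which (\ref{ks}) with the minus sign and period $l$ is chaotic, with amplitude and rate of order $\delta$.
\end{theorem}

The nonlocal term is the cause of this chaos. It detaches the unstable band of wave numbers from $k=0$, so that a wave and its second harmonic can be neutral together while all higher harmonics are damped. The two modes then obey the wave coupling equations of Vyshkind and Rabinovich \cite{VR}. Chaos in those equations was observed numerically in \cite{VR,WFO}, and Hughes and Proctor \cite{HP} reduced them asymptotically to a one-dimensional map when the growth rate is small. We use that idea. For the $1:2$ resonance in general see \cite{AGH,PK}. Our contribution is a proof of a horseshoe that survives perturbations depending on the whole trajectory, and a reduction of the free boundary problem that is valid for all time and uniform in the long-wave limit.

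Section 2 introduces the function spaces. In Section 3 we construct the horseshoe. Theorem \ref{model} is proved in Section 4 and Theorem \ref{main} in Section 5. Section 6 summarizes the results and their limits.

\section{Preliminaries}

Throughout, $\langle a\rangle=1+|a|$ and $r=20$. We need algebras of bounded functions of time on which Fourier multipliers act simply, and we use those of Sj\"ostrand \cite{Sj}. Fix an even $\beta\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\beta(\cdot-j)=1$. For a bounded continuous function $v(\tau)$ put
\[
\Delta_jv=\beta(-i\p_\tau-j)v,\qquad
\|v\|_{M^p}=\sum_j\langle j\rangle^p\sup_\tau|\Delta_jv(\tau)| .
\]
Each $\Delta_j$ is a convolution, and the modulus of its kernel is integrable and independent of $j$. For integers $p\ge0$ we have $C_b^{p+2}\subset M^p\subset C_b^p$.

Now let $v=\sum_nv_n(t)e^{ikx}$, where $k=nk_1$ and $k_1>0$. Fix a rate $\nu>0$ and let $\Delta_j$ act in the slow time $\tau=\nu t$. Given norms $|\cdot|_{nj}$ on the values of $v_n$, uniformly comparable for adjacent $j$, we form the Banach space with norm
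\begin{equation}\label{norm}
\|v\|=\sum_{n,j}\langle n\rangle^r\langle j\rangle^r\sup_t|\Delta_jv_n(t)|_{nj}.
\end{equation}
For scalar values, the choice $\kk^p|\cdot|$ defines $\cA^p$. For values that are functions of $z\in(0,1)$, the choice
\[
\|\varphi\|_p=\sum_{i=0}^p\kk^{p-i}\|\p_z^i\varphi\|_{L^2(0,1)},\qquad p=0,1,2,
\]
defines $\cH^p$. We recall that $\|\varphi\|_{L^\infty}\le C\kk^{-1/2}\|\varphi\|_1$.

\begin{lemma}\label{alg}
The following hold with constants independent of $k_1$ and $\nu$.
\begin{enumerate}
\item[(a)] $M^p$ and $\cA^p$ $(p\ge0)$, $\cH^1$ and $\cH^2$ are algebras, and $\cH^1\cdot\cH^0\subset\cH^0$.
\item[(b)] Let the operators $m_n(\omega)$ be holomorphic in $|\mathrm{Im}\,\omega|<\nu$. Suppose that for $|\omega-\nu j|\le3\nu$ they have norm at most $Q$ from $|\cdot|_{nj}$ to $|\cdot|'_{nj}$. Then $m_n(-i\p_t)$ has norm at most $CQ$ between the corresponding spaces.
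\item[(c)] The norms above are lower semicontinuous along bounded sequences for which each $v_n(t)$ converges weakly.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof}. The function $\Delta_j(\Delta_{j_1}v\,\Delta_{j_2}w)$ vanishes unless $|j-j_1-j_2|\le2$. The weights are submultiplicative, and (a) follows from the Leibniz rule and the $L^\infty$ bound above.

For (b), multiply the symbol by a cutoff that equals one for $|\omega-\nu j|\le\nu$ and vanishes for $|\omega-\nu j|\ge 2\nu$. Cauchy's estimates and two integrations by parts bound the resulting kernel in $\tau$ by $CQ\langle\tau\rangle^{-2}$.

Part (c) follows from dominated convergence in the convolutions and Fatou's lemma. \qed

In particular, $(1+\p_\tau)^{-1}$ maps $M^p$ boundedly into $M^{p+1}$. Closed balls of $M^p(\real;\mathbb C^2)$, $p\ge1$, are compact for locally uniform convergence.

\section{A Horseshoe for Two Resonant Modes}

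For $\ba=(A,B)\in\mathbb C^2$ and small $\mu>0$, let $\dot\ba=f(\ba)$ denote the system
\begin{equation}\label{ode}
\dot A=\Big(-1+\frac{i\mu}6\Big)A-\bar AB,\qquad
\dot B=\Big(\mu+\frac{4i\mu}3\Big)B+A^2 .
\end{equation}
It is invariant under the rotations $(A,B)\mapsto(e^{i\xi}A,e^{2i\xi}B)$, which will correspond to translations in $x$. For $A\ne0$ define rotation invariant real coordinates by
\[
Z=|A|^2,\qquad B\bar A/A=X-i(Y+\mu/2).
\]
Then
\begin{equation}\label{xyz}
\dot X=\mu X+Z-2Y^2-\mu Y,\qquad
\dot Y=(2X+\mu)Y+\tfrac12\mu^2,\qquad
\dot Z=-2(1+X)Z .
\end{equation}
The region $Y\ge0$ is forward invariant. In it we write $B\bar A/A=be^{-i\phi}$, with $b=|B|$ and $0<\phi<\pi$, and find
\begin{equation}\label{polar}
\dot b=\mu b+Z\cos\phi,\qquad \dot\phi=2Y-Z(Y+\mu/2)/b^2 .
\end{equation}
We use the section
\[
\Sigma=\{X=-1,\ |A|\ge\tfrac15\}
\]
and its compact subset
\[
\mathcal N=\{X=-1,\ |A|\in I_0\cup I_1,\ 0\le Y\le\mu\}.
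\]

Let $\Psi(b)=b-\log b$. For $\rho\in I_0\cup I_1$ define $F(\rho)>0$ by
\[
\Psi(1+F(\rho))=\Psi(|\rho-1|).
\]
The function $\Psi$ decreases on $(0,1)$ and increases on $(1,\infty)$, and
\[
\Psi(\tfrac54)<\Psi(\tfrac34)<\Psi(\tfrac32),\qquad
\Psi(\tfrac12)<\Psi(2),\qquad
\Psi(\tfrac{11}4)<\Psi(\tfrac18)<\Psi(4).
\]
Hence
\begin{equation}\label{F}
\tfrac14<F<3,\qquad F(\tfrac12)<1,\qquad F(\tfrac78)=F(\tfrac98)>\tfrac74,\qquad F(\tfrac74)<\tfrac12 .
\end{equation}
Thus $F$ stretches $I_0$ across $I_1$, and it stretches $I_1$ across both intervals.

\begin{lemma}\label{return}
For small $\mu$, every orbit of (\ref{ode}) that starts in $\mathcal N$ with $|A|=\rho$ returns to $\Sigma$. The first return is transversal, occurs after a time greater than $2$, and satisfies
\[
|A|=F(\rho)+o(1),\qquad 0<Y\le5\mu^2,
\]
where $o(1)\to0$ as $\mu\to0$, uniformly on $\mathcal N$.
\end{lemma}

\noindent{\bf Proof}. Put $\ell=\log(1/\mu)$ and $b_0=|\rho-1|\in[\frac18,\frac34]$.

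{\em Step 1: the burst ends.} On any fixed interval $[0,T]$, the solution of (\ref{xyz}) converges in $C^1$, as $\mu\to0$, to
\[
X=-1+\rho\tanh\rho\tau,\qquad Y=0,\qquad Z=\rho^2\,\mathrm{sech}^2\rho\tau .
\]
In particular $X>-1$ on $(0,T]$. If $T$ is large, then $b(T)$ is close to $b_0$ and $Z(T)$ is small.

While $b\le\frac78$ we have $-4Z\le\dot Z\le-Z/4$ and $|\dot b|\le\mu+Z$. Therefore
\[
|b-b(T)|\le4Z(T)+50\mu\ell,\qquad \tfrac1{10}\le b\le\tfrac78\qquad\mbox{on }[T,50\ell].
\]
Since $T$ can be taken arbitrarily large, on $[9\ell,50\ell]$ we obtain
\[
b=b_0+o(1),\qquad Z<\mu^2,\qquad \log Z=O(\ell).
\]
On the same interval $Y\ge c\mu^2$, because $\dot Y\ge-CY+\mu^2/2$.

{\em Step 2: the phase turns.} On $[9\ell,50\ell]$, these bounds and (\ref{polar}) give $\dot\phi\ge Y>0$.

While $\phi\le\pi/4$ we have $X\ge\frac1{15}$ and $\dot Y\ge Y/8$. Since $c\mu^2\le Y\le1$, this lasts at most $17\ell$. While $\pi/4\le\phi\le3\pi/4$ we have $Y\ge\frac1{20}$, so this lasts at most $10\pi$. Afterwards $X\le-\frac1{15}$ and
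\[
\dot Y\le-Y/8+\mu^2/2 ,
\]
so that $Y\le5\mu^2$ after a further time $16\ell$. This bound persists for as long as $X\le-\frac1{15}$. At $\tau=50\ell$ we therefore have $Y\le5\mu^2$ and $X=-b_0+o(1)$.

{\em Step 3: slow growth.} Put $\xi=-X$. After time $50\ell$, and while $Z\le\mu^2$ and $\frac1{15}\le\xi\le5$, we have
\[
\dot\xi=\mu\xi+O(\mu^2)>0,\qquad
\frac d{d\tau}\big(2\Psi(\xi)-\mu\log Z\big)=O(\mu^2).
\]
By the first relation this stage lasts a time $O(1/\mu)$. By the second,
\[
2\Psi(\xi)-\mu\log Z=2\Psi(b_0)+o(1)
\]
throughout the stage. As $\log Z<0$, the variable $\xi$ cannot reach $5$. So the stage ends with $Z=\mu^2$ and $\dot Z\ge0$, that is, with $\xi\ge1$. At that moment $\Psi(\xi)=\Psi(b_0)+o(1)$, whence $\xi=1+\rho'+o(1)$, where $\rho'=F(\rho)$.

{\em Step 4: the next burst.} While $X\le-1$ and the solution is bounded, $Z$ is nondecreasing, $Y\le5\mu^2$, and
\[
\frac d{d\tau}\big((X+1)^2+Z\big)=O(\mu).
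\]
Hence $(X+1)^2+Z=\rho'^2+o(1)$ during a further time $10\ell$, or until $X=-1$. While $Z\le\rho'^2/2$, this gives $X+1\le-\frac18$ and $\dot Z\ge Z/4$, which can last at most $9\ell$. After that $\dot X\ge\rho'^2/3$. So $X$ reaches $-1$ transversally within a bounded time, with $Z=\rho'^2+o(1)$.

In each stage either $X\neq-1$ or $Z\le\mu^2$, so this is the first return to $\Sigma$. \qed

We now fix $\mu<\frac15$ so small that the strict inequalities (\ref{F}) hold with $F$ replaced by the value of $|A|$ at the return, for all initial $Y\in[0,\mu]$.

Consider the forced system
\begin{equation}\label{forced}
\dot\ba=f(\ba)+g(\tau),\qquad \sup|g|\le\eta .
\end{equation}
The unforced orbit segments of Lemma \ref{return} form a compact family. They leave $\Sigma$ transversally and first return transversally, at interior points of $\Sigma$. Hence there are constants $\eta\in(0,1]$ and $T_0$ for which the following is true.

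\medskip\noindent
{\bf (R)} {\em Every solution of (\ref{forced}) that starts in $\mathcal N$ first returns to $\Sigma$ after a time in $[1,T_0]$. Until then it stays in a fixed compact subset of $\{A\ne0\}$. It crosses $\Sigma$ uniformly transversally, with $0<Y<\mu$, and the value of $|A|$ there obeys (\ref{F}) in place of $F$. The return time and the return point depend continuously on the initial time, the initial point and $g$.}
\medskip

Let
\[
\mathcal D=\{\ba:\|\ba\|_{M^{r+1}}\le K\},\qquad \mathcal G=\{g:\|g\|_{M^r}\le\eta\},
\]
both with the topology of locally uniform convergence. The next result adapts the method of covering relations \cite{ZG} to a perturbation that depends on the past and the future of the solution.

\begin{proposition}\label{horse}
There are absolute constants $K$ and $c_0>0$ with the following property. Let $G:\mathcal D\to\mathcal G$ be continuous and commute with translations in $\tau$. Then for every admissible $s$ the equation
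\begin{equation}\label{fde}
\dot\ba=f(\ba)+G[\ba]
\end{equation}
has a solution in $\mathcal D$ that meets $\Sigma$ exactly at times $\tau_m$, $m\in\mathbb Z$, where
\[
\tau_0=0,\qquad 1\le\tau_{m+1}-\tau_m\le T_0,\qquad \ba(\tau_m)\in\mathcal N,\qquad |A(\tau_m)|\in I_{s_m}.
\]
If $s_m\ne s'_m$ for some $1\le m\le M$, then at some time in $[0,(M+1)T_0]$ the two solutions are at distance at least $c_0$ modulo rotations.
\end{proposition}

\noindent{\bf Proof}. Let $K_0$ bound the orbit segments in (R). For a measurable function $\ba$ with $|\ba|\le K_0$ and for $g\in\mathcal G$, apply the map
\[
\ba\mapsto(1+\p_\tau)^{-1}(\ba+f(\ba)+g)
\]
$r+4$ times, and call the result $\mathcal S(\ba,g)$. Three applications give a function in $C^2_b\subset M^0$, and each further one gains an order. Hence $\|\mathcal S(\ba,g)\|_{M^{r+1}}\le K$ for an absolute constant $K$, which is the one we use.

The map $\mathcal S$ commutes with translations. It is continuous into $\mathcal D$ when $\ba$ is given the $L^1_{loc}$ topology. If $\ba$ solves (\ref{forced}) on $\real$, then $\mathcal S(\ba,g)=\ba$.

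Fix $M$. Consider the compact convex set of all
\[
\big((\rho_m,Y_m)_{|m|\le M},\,g\big),\qquad \rho_m\in I_{s_m},\quad 0\le Y_m\le\mu,\quad g\in\mathcal G .
\]
Let $\rho_{M+1}$ be the midpoint of $I_{s_{M+1}}$. To each element of the set we associate a chain of solutions of (\ref{forced}). The $m$th piece starts in $\mathcal N$ with $(|A|,Y)=(\rho_m,Y_m)$ and runs until it returns to $\Sigma$, where $(|A|,Y)=(\rho'_m,Y'_m)$. The first piece starts at time $0$ with $A>0$. Each later piece takes its starting time and its value of $\arg A$ from the end of the preceding one. Let $\ba$ be this chain, extended by zero to $\real$.

Put $\sigma_m=1$ if $s_m=0$ and $\sigma_m=-1$ if $s_m=1$. Let $P_m$ be the nearest-point projection onto $I_{s_m}$. Define a map of the set into itself by
\[
\rho_m\mapsto P_m\big(\rho_m-\sigma_m(\rho'_m-\rho_{m+1})\big),\qquad
Y_m\mapsto Y'_{m-1},\qquad
g\mapsto G[\mathcal S(\ba,g)],
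\]
with $Y'_{-M-1}=0$. By (R) it is continuous, so it has a fixed point by the Schauder-Tychonoff theorem.

By (\ref{F}) and admissibility, $\sigma_m(\rho'_m-\rho_{m+1})$ is negative when $\rho_m$ is the left endpoint of $I_{s_m}$, and positive when it is the right endpoint. At a fixed point, therefore, $\rho_m$ is interior and $\rho'_m=\rho_{m+1}$. The pieces then join to form a single solution of (\ref{forced}), with $g=G[\mathcal S(\ba,g)]$.

Translate time so that the piece with $m=0$ starts at $0$, and let $M\to\infty$. Along a subsequence, $\ba$, $g$ and all the crossing times converge. The limit solves (\ref{forced}) on $\real$. Hence $\ba=\mathcal S(\ba,g)\in\mathcal D$ and $g=G[\ba]$. By (R), the limit has no other crossings of $\Sigma$.

Finally, suppose that two such solutions stay within $c_0$ of each other, modulo rotations, on $[0,(M+1)T_0]$. If $c_0$ is small, uniform transversality shows that each crossing of one in $[1,MT_0]$ lies within time $\frac14$ of a crossing of the other, at which $|A|$ differs by less than $\frac14$. Successive crossings are at least one unit of time apart, and $I_0$ and $I_1$ are at distance $\frac14$. By induction, $|\tau_m-\tau'_m|<\frac14$ and $s_m=s'_m$ for $1\le m\le M$. \qed

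\section{The Nonlocal Kuramoto-Sivashinsky Equation}

We prove Theorem \ref{model}. The argument is a simple version of the one needed for the fluid.

Let $k_1=2\pi/l$ and $k=nk_1$. The linear part of (\ref{ks}), with the minus sign, has eigenvalues $\lambda_n+i\delta k^3$, where
\[
\lambda_n=-k^2(1-\alpha|k|+k^2).
\]
At $(\alpha,k_1)=(3/\sqrt2,1/\sqrt2)$ we have $\lambda_n=-\frac14n^2(|n|-1)(|n|-2)$, and $(\alpha,k_1)\mapsto(\lambda_1,\lambda_2)$ is a local diffeomorphism there. Put
\[
\nu=6\cdot2^{-3/2}\delta/\mu,\qquad \kappa=\nu/k_1 .
\]
We take the open set of nearby parameters on which $|\lambda_1+\nu|<\delta^2$ and $|\lambda_2-\mu\nu|<\delta^2$. On it, $\lambda_n\le-cn^4$ for $|n|\ge3$.

Given $\ba\in\mathcal D$, set
\begin{equation}\label{uc}
u^c=\kappa\big(A(\nu t)e^{ik_1x}-iB(\nu t)e^{2ik_1x}\big)+\mbox{complex conjugate}.
\end{equation}
We seek $u=u^c+u^s$, where $u^s$ contains only the modes $|n|\ge3$. The equations for these modes read
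\[
u^s_n=m_n(-i\p_t)(u^2)_n,\qquad
m_n(\omega)=\frac{-ik/2}{i\omega-\lambda_n-i\delta k^3}.
\]
The symbol is bounded for $|\mathrm{Im}\,\omega|<\nu$. By Lemma \ref{alg}, the right side is a contraction on a ball of radius $C\delta^2$ in $\cA^0$. This determines $u^s=u^s[\ba]$.

We have $u^2=(u^c)^2+O(\delta^3)$ in $\cA^0$. The quadratic terms in the equations for the modes $1$ and $2$ are therefore $-\nu\kappa\bar AB$ and $-i\nu\kappa A^2$, up to $O(\delta^3)$. After division by $\nu\kappa$, these two equations become (\ref{fde}) with $\|G[\ba]\|_{M^r}\le C\delta$.

By uniqueness, $G$ commutes with translations. Suppose that $\ba^{(i)}\to\ba$ in $\mathcal D$. By the Arzel\`a-Ascoli theorem and Lemma \ref{alg}(c), any subsequence of $u^s[\ba^{(i)}]$ has a further subsequence that converges locally, with its derivatives of low order, to a solution in the same ball. That solution must be $u^s[\ba]$. So $G$ is continuous.

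For small $\delta$, Proposition \ref{horse} applies and gives (i) and (ii) of Definition \ref{def}. The uniform bound in $\cA^0$ gives (iii). \qed

\section{The Navier-Stokes Film}

In this section $k_1=\e$ and $k=n\e$. Constants may depend on $\theta$ but not on $\e$, $n$ or $R$. We choose $R_0$ small and then $\e_0$ small. From now on $x$ denotes the coordinate $x-2t$, which moves with the speed of long waves.

\subsection{Formulation on a fixed strip}

Write $\bu=(U(y),0)+\bv$, with $\bv=(\psi_y,-\psi_x)$ and $\psi=\psi_y=0$ at $y=0$. Subtract the pressure $2(1-y)\cot\theta$. The flat flow solves (\ref{ns}) in all of $\Omega(t)$. The stress condition in (\ref{bc}) says that the stress $\mathbf T'$ of the perturbation satisfies
\[
\mathbf T'\mathbf N=-\Pi\,\mathbf N+2h(1,-h_x),\qquad \mathbf N=(-h_x,1),
\]
where
\[
\Pi=2h\cot\theta-S\,\p_x\frac{h_x}{\sqrt{1+h_x^2}}-W(|\mathbf E|^2-1).
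\]
Let $\bw=(\varphi_y,-\varphi_x)$, where $\varphi$ is periodic and $\varphi=\varphi_y=0$ at $y=0$. Let $D$ denote the symmetric gradient. For smooth functions, the momentum equation and the stress condition together are equivalent to
\begin{align}
&\int_{\Omega(t)}\Big\{R\big[\bv_t+(U-2)\bv_x+U'v_2\mathbf e_1+\bv\cdot\nabla\bv\big]\cdot\bw+2D\bv:D\bw\Big\}\,dx\,dy\nonumber\\
&\qquad=\int\big\{2h(w_1-h_xw_2)-\Pi_x\varphi\big\}_{y=1+h}\,dx\qquad\mbox{for all such }\varphi.\label{weak}
\end{align}

Following Beale \cite{Bea}, we flatten the domain by means of a smoothing extension of $h$:
\[
y=z+\tilde h(x,z,t),\qquad \tilde h_n=h_n\,z\,e^{-|k|(1-z)},\qquad J=1+\tilde h_z .
\]
The area element is $J\,dx\,dz$. The derivatives $\p_y$, $\p_x$, $\p_t$ become
\[
J^{-1}\p_z,\qquad \p_x-J^{-1}\tilde h_x\p_z,\qquad \p_t-J^{-1}\tilde h_t\p_z .
\]
Our unknown is $\chi=\psi-\tilde h^3/3$. Its Fourier coefficients lie in
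\[
\mathcal V=\{\varphi\in H^2(0,1):\varphi(0)=\varphi'(0)=0\}.
\]
Since $\int_0^{1+h}U\,dy=\frac23+h-\frac13h^3$, the total flux is $\frac23+h+\chi|_{z=1}$. So the kinematic condition is exactly linear:
\begin{equation}\label{kin}
h_t-h_x+\chi_x|_{z=1}=0 .
\end{equation}

Testing (\ref{weak}) with $\bar\varphi(z)e^{-ikx}$, $\varphi\in\mathcal V$, and averaging over a period, we write it as
\begin{equation}\label{LN}
\mathcal L(\chi,h)=N(\chi,h),
\end{equation}
where $\mathcal L$ is the linear part. We shall see in (\ref{field}) that the linear part of $|\mathbf E|^2-1$ has symbol $2|k|$. Thus, on functions proportional to $e^{i(kx+\omega t)}$,
\[
\mathcal L(\chi,h)=\cB\chi-2h\ell_1+ik\Gamma_nh\,\ell_0,\qquad
\Gamma_n=2\cot\theta-2W|k|+Sk^2 .
\]
Here $\ell_0(\varphi)=\bar\varphi(1)$, $\ell_1(\varphi)=\bar\varphi'(1)$, and
\begin{align*}
(\cB\chi)(\varphi)=\int_0^1\Big\{&4k^2\chi'\bar\varphi'+(\chi''+k^2\chi)(\bar\varphi''+k^2\bar\varphi)\\
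&+iR\big(\omega+k(U-2)\big)(\chi'\bar\varphi'+k^2\chi\bar\varphi)-iRkU'\chi\bar\varphi'\Big\}\,dz .
\end{align*}

\subsection{The linear problem}

Let
\[
\tn\varphi=\|\varphi\|_2+(R|\omega|)^{1/2}\|\varphi\|_1,
\]
and let $\|\cdot\|_*$ be the dual norm. The first line of $\cB$ is the viscous form. By Korn's inequality in a strip, for fields vanishing on the bottom, it is comparable to $\|\chi\|_2^2$ when $\varphi=\chi$, uniformly in $k$. The terms with the factor $Rk$ are bounded by $CR\|\chi\|_2\|\varphi\|_2$. So for $R\le R_0$ and $|\mathrm{Im}\,\omega|\le1$,
\begin{equation}\label{coer}
\mathrm{Re}\,(\cB\chi)(\chi)\ge c\|\chi\|_2^2,\qquad |(\cB\chi)(\chi)|\ge c\tn\chi^2 .
\end{equation}
By the Lax-Milgram lemma $\cB$ is invertible and $\tn{\cB^{-1}\mathcal F}\le C\|\mathcal F\|_*$. The inverse is holomorphic in $\omega$. We shall use the trace bounds
\[
|\varphi(1)|\le C\kk^{-3/2}\|\varphi\|_2,\qquad |\varphi'(1)|\le C\kk^{-1/2}\|\varphi\|_2 .
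\]

Define
\[
q(k,\omega)=2(\cB^{-1}\ell_1)(1),\qquad m(k,\omega)=(\cB^{-1}\ell_0)(1).
\]
At $k=\omega=0$ we have $2\cB^{-1}\ell_1=z^2$ and $\cB^{-1}\ell_0=e:=z^2/2-z^3/6$. Applying $\cB$ to $z^2$ and using the resolvent identity, we find for $|k|\le1$ that
\begin{equation}\label{q}
|q-1|\le C(k^2+R|k|+R|\omega|),\qquad
|(q,m)(k,\omega)-(q,m)(k,0)|\le C|\omega| .
\end{equation}
At $\omega=0$ the form is a polynomial in $ik$ and $R$ with real coefficients. Hence
\[
q(k,0)=1+iq_1k-q_2k^2+O(k^3),\qquad m(k,0)=\tfrac13+im_1k+O(k^2),
\]
with real coefficients that are continuous in $R$. Since $\int_0^1\chi''e''\,dz=\chi(1)$ for $\chi\in\mathcal V$, testing with $e$ gives
\[
q_1=R\int_0^1(4z-2z^2)e'\,dz=\frac{8R}{15},\qquad
q_2\big|_{R=0}=\int_0^1(8ze'+2e+z^2e'')\,dz=2 .
\]
We may therefore assume that $d:=q_2-3m_1q_1$ lies in $[1,3]$, and that
\[
s_0:=\cot\theta-\tfrac45R\ge\tfrac12\cot\theta .
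\]

We now choose the parameters. Put
\[
\gamma=6d/\mu,\qquad \nu=\gamma\e^3,\qquad \kappa=\gamma\e^2/4,
\]
and let $(S,W)$ range over the open parallelogram
\begin{equation}\label{par}
\big|\Gamma_1-\tfrac85R-3\gamma\e\big|<\e^2,\qquad
\big|\Gamma_2-\tfrac85R+\tfrac34\gamma\mu\e\big|<\e^2 .
\end{equation}
Then $\e^2S=s_0+O(\e)$ and $\e W=\frac32s_0+O(\e)$. Consequently
\[
\Gamma_n=\tfrac85R+s_0(|n|-1)(|n|-2)+O(\e n^2),
\]
and $cn^2\le\Gamma_n\le Cn^2$ for $|n|\ge3$. For $n=1,2$ let
\begin{align*}
\lambda_n&=-ik\big(q(k,0)-1\big)-k^2\Gamma_nm(k,0)\\
&=k^2(q_1-\Gamma_n/3)+ik^3(q_2-m_1\Gamma_n)+O(\e^4).
\end{align*}
By (\ref{par}),
\begin{equation}\label{lam}
\lambda_1=\nu\Big(-1+\frac{i\mu}6\Big)+O(\e^4),\qquad
\lambda_2=\nu\Big(\mu+\frac{4i\mu}3\Big)+O(\e^4).
\end{equation}

The higher modes include weakly damped capillary waves. The next lemma shows that they cost only one power of $\e$.

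\begin{lemma}\label{lin}
Let $|n|\ge3$ and $|\mathrm{Im}\,\omega|<\nu$. The system
\[
\mathcal L(\chi,h)=\mathcal F,\qquad (\omega-k)h+k\chi(1)=0
\]
has a unique solution, which is holomorphic in $\omega$, and
\[
\tn\chi+\big(\kk^{3/2}+\kk^{1/2}|\omega|\big)|h|\le C\e^{-1}\|\mathcal F\|_* .
\]
\end{lemma}

\noindent{\bf Proof}. Eliminating $\chi$ gives
\begin{equation}\label{disp}
\big[i\omega+k^2\Gamma_nm+ik(q-1)\big]h=-ik(\cB^{-1}\mathcal F)(1).
\end{equation}
The estimate implies that the bracket does not vanish, so it suffices to prove the estimate. The second equation gives $\kk^{1/2}|\omega||h|\le\kk^{3/2}|h|+C\|\chi\|_2$, so we may omit the term with $|\omega|$. Put $\Theta=R|\omega|/\kk^2$.

{\em Case 1: $\Theta\le1$.} Here $\tn\cdot$ is equivalent to $\|\cdot\|_2$. Testing with $z^2e^{-|k|(1-z)}$ shows that $\|\ell_0\|_*$ is comparable to $\kk^{-3/2}$. With $\zeta=\cB^{-1}\ell_0$ we have $\bar m=(\cB\zeta)(\zeta)$. Hence, by (\ref{coer}),
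\[
\mathrm{Re}\,m\ge c\kk^{-3},\qquad |m|\le C\kk^{-3}.
\]
The quantity $P=k^2\Gamma_n\kk^{-3}$ is comparable to $\e^{-2}k^4\kk^{-3}$, and so $P\ge c\e^2$, which is much larger than $\nu$. It follows that
\[
|i\omega+k^2\Gamma_nm|\ge c(|\omega|+P).
\]
For $|k|\le1$, (\ref{q}) gives $|k(q-1)|\le C(\e+R)P+CR|\omega|$. For $|k|\ge1$ we have $|q|\le C$, and $|k(q-1)|\le C\e^2P$. So the bracket in (\ref{disp}) has modulus at least $cP$, and
\[
|k|\Gamma_n\kk^{-3/2}|h|\le C\|\mathcal F\|_* .
\]
Since $|k|\Gamma_n\ge c\e\kk^3$, this is the required bound for $h$. The bound for $\chi$ follows from $\chi=\cB^{-1}(\mathcal F+2h\ell_1-ik\Gamma_nh\ell_0)$.

{\em Case 2: $\Theta>1$.} Here $|\omega|\ge2|k|$, and the second equation gives
\begin{equation}\label{hb}
|h|\le CR\,\Theta^{-1}\kk^{-5/2}\|\chi\|_2 .
\end{equation}
Test the first equation with $\chi$ and use the second. The result is
\[
(\cB\chi)(\chi)-i(\bar\omega-k)\Gamma_n|h|^2=2h\bar\chi'(1)+\mathcal F(\chi).
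\]
By (\ref{hb}), $|h\chi'(1)|\le CR\|\chi\|_2^2$. Since $\Gamma_n\le C\e^{-2}k^2$, the term containing $\Gamma_n$ has real part $O(\e)\|\chi\|_2^2$ and modulus at most $C\e^{-2}\Theta^{-1}\|\chi\|_2^2$. Taking real parts and then moduli, and using (\ref{coer}), we obtain
\[
\|\chi\|_2^2\le C\|\mathcal F\|_*\tn\chi,\qquad
\tn\chi^2\le C(1+\e^{-2}\Theta^{-1})\|\mathcal F\|_*\tn\chi .
\]
Also $\tn\chi^2\le C\Theta\|\chi\|_2^2$ by the definition of the norm. Since $\min(\Theta,\e^{-2}\Theta^{-1})\le\e^{-1}$, we conclude that $\tn\chi\le C\e^{-1}\|\mathcal F\|_*$. The bound for $h$ follows from (\ref{hb}). \qed

\subsection{The nonlinear terms}

Let $\cX$ be the space (\ref{norm}) of $\mathcal V$-valued functions built on the norms
\[
\|\varphi\|_2+\varrho_j\|\varphi\|_1,\qquad \varrho_j=(R\nu\langle j\rangle)^{1/2}.
\]
These are equivalent to $\tn\varphi$ when $|\omega-\nu j|\le3\nu$. Let $\cX^*$ be the space (\ref{norm}) built on the dual norms, and put
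\[
\|h\|_{\cZ}=\|h\|_{\cA^{3/2}}+\|h_t\|_{\cA^{1/2}} .
\]
The extension satisfies $\|\tilde h\|_{\cH^2}+\|\tilde h_t\|_{\cH^1}\le C\|h\|_{\cZ}$. We split $N=N_1+N_2$, where $N_2$ comes from the nonlinear part of $\Pi$.

\begin{lemma}\label{N1}
On a ball about the origin in $\cX\times\cZ$, of radius independent of $\e$, the map $N_1$ is analytic into $\cX^*$, and
\[
\|N_1(\chi,h)\|_{\cX^*}\le C(\|\chi\|_\cX+\|h\|_\cZ)^2 .
\]
\end{lemma}

\noindent{\bf Proof}. Here $\nabla=(\p_x,\p_z)$. We let $Q$ stand for any polynomial in $z$, $\tilde h$, $\nabla\tilde h$ and $J^{-1}$. By Lemma \ref{alg}, each such $Q$ is an analytic function of $h$ with values in $\cH^1$. Also $\psi=\chi+\tilde h^3/3\in\cH^2$.

The velocity has the form $Q\nabla\psi\in\cH^1$. Its gradient has the form
\[
Q\nabla^2\psi+Q\nabla^2\tilde h\,\nabla\psi\in\cH^0 .
\]
The same formulas hold for the test field, with $\varphi$ in place of $\psi$. So the viscous term pairs $\nabla^2\varphi$ with an element of $\cH^0$, and pairs $\nabla\varphi$ with a product of two elements of $\cH^0$. Such a product is integrable in $z$, and $\|\nabla\varphi\|_{L^\infty}\le C\|\varphi\|_2$. Both pairings are therefore bounded in $\cX^*$. The boundary term pairs $\nabla\varphi(1)$ with the trace of an element of $\cH^1$, and is bounded as well.

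Since $\tilde h_t\in\cH^1$, every inertial term pairs $\nabla\varphi$ with an element of $\cH^0$, with one exception. The exception is
\[
R\int(Q-Q|_{h=0})\,\nabla\chi_t\,\nabla\bar\varphi\,dz .
\]
Let $\chi$ and $Q-Q|_{h=0}$ be localized at time frequencies $j_1$ and $j_2$, and the output at $j$. For $R>0$ the integral is at most
\[
C\,\frac{\varrho_{j_1}}{\varrho_j}\,\big(\varrho_{j_1}\|\chi\|_1\big)\,\|Q-Q|_{h=0}\|_1\,\big(\varrho_j\|\varphi\|_1\big),
\]
where the norms of the localized functions are understood as suprema in time. As $|j-j_1-j_2|\le2$,
\[
\langle j\rangle^r\varrho_{j_1}/\varrho_j=\langle j\rangle^{r-1/2}\langle j_1\rangle^{1/2}\le C\langle j_1\rangle^r\langle j_2\rangle^r .
\]
So this term is also a bounded bilinear expression.

Thus $N_1$ is a uniformly bounded analytic map. By its definition it has no constant or linear part, and the estimate follows. \qed

\begin{lemma}\label{N2}
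On any set of the form $\|h_x\|_{\cA^{1/2}}\le C_1\e^3$, with $\e$ small, the map $N_2$ has size $O(\e^5)$ in $\cX^*$ and Lipschitz constant $O(\e^2)$ with respect to $\|h\|_\cZ$.
\end{lemma}

\noindent{\bf Proof}. We first solve (\ref{el}). Let
\[
\delta_\xi h=\frac{h(x)-h(x-\xi)}{\xi},\qquad
\mathcal K\sigma(x)=\frac1\pi\,\mathrm{p.v.}\!\int_\real\frac{\delta_\xi h-h_x(x)}{1+(\delta_\xi h)^2}\,\frac{\sigma(x-\xi)}{\xi}\,d\xi .
\]
Place a periodic charge $\sigma(x)\,dx$ on the surface and add the constant field $(0,\frac12)$. The total field tends to $(0,\frac12(1\pm\sigma_0))$ as $y\to\pm\infty$, where $\sigma_0$ is the mean of $\sigma$. Its limits on the two sides of the surface satisfy
\[
\mathbf E^\pm\cdot\mathbf N=\tfrac12(1+\mathcal K\sigma\pm\sigma).
\]
Suppose that $\sigma=1+\mathcal K\sigma$. Then $\mathbf E^-\cdot\mathbf N=0$. Conservation of flux gives $\sigma_0=1$, and uniqueness for the Neumann problem gives $\mathbf E=0$ below the surface. The tangential component is continuous. So the field above the surface solves (\ref{el}), and on the surface $|\mathbf E|^2=\sigma^2/(1+h_x^2)$.

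We estimate $\mathcal K$ in the Fourier algebra, as in \cite{CCGS}. Write $\delta_\xi h=\int_0^1h_x(x-a\xi)\,da$ and expand $\mathcal K$ in powers of $h_x$. Since
\[
\frac1\pi\,\mathrm{p.v.}\!\int e^{-ib\xi}\,\frac{d\xi}\xi=-i\,\mathrm{sgn}\,b,
\]
each term is a multilinear multiplier in $x$, applied to $h_x,\dots,h_x,\sigma$, whose symbol is an average of numbers of modulus at most one. In $t$ it is a pointwise product. So the terms of degree $p$ have norm at most $C^p\|h_x\|_{\cA^0}^p$ as operators on $\cA^0$.

Hence $\sigma=(I-\mathcal K)^{-1}1$ is an analytic function of $h_x$ on a fixed ball of $\cA^0$. Its linear part is $H(h_x)$, and so
\begin{equation}\label{field}
|\mathbf E|^2-1=2H(h_x)+O(\|h_x\|_{\cA^0}^2)\qquad\mbox{in }\cA^0 .
\end{equation}

The functional $\varphi\mapsto k\Pi_n\bar\varphi(1)$ has norm at most $C\kk^{-1/2}|\Pi_n|$. The nonlinear part of the curvature is the $x$-derivative of a term of order three in $h_x$, which we estimate in the algebra $\cA^{1/2}$. With $a=\|h_x\|_{\cA^{1/2}}$, the size of $N_2$ is therefore at most $C(Wa^2+Sa^3)$, and its Lipschitz constant is at most $C(Wa+Sa^2)$. The lemma follows, since $W=O(\e^{-1})$ and $S=O(\e^{-2})$. \qed

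\subsection{Proof of Theorem \ref{main}}

We solve for everything but the two critical modes in spaces of functions bounded on the whole time axis, in the manner of center manifold theory \cite{VI}.

{\em Step 1: the damped modes.} Given $\ba\in\mathcal D$, define $h^c$ by the right side of (\ref{uc}), with the present values of $\kappa$, $\nu$ and $k_1$. Put $\chi^0=z^2h^c$. Since $\|\ba\|_{M^{r+1}}\le K$,
\[
\|\chi^0\|_\cX+\|h^c\|_\cZ\le C\e^2,\qquad
\|h^c_x\|_{\cA^{1/2}}+\|\mathcal L(\chi^0,h^c)\|_{\cX^*}\le C\e^3 .
\]
The last bound holds because $\cB z^2=2\ell_1$ at $k=\omega=0$.

We seek $\chi=\chi^0+\chi^1$ and $h=h^c+h^s$, where $h^s$ contains only the modes $|n|\ge3$. We impose (\ref{LN}) for all $n$, and (\ref{kin}) for $|n|\ge3$. These conditions are equivalent to
\begin{equation}\label{fix}
(\chi^1,h^s)=\mathcal M\big[N(\chi^0+\chi^1,h^c+h^s)-\mathcal L(\chi^0,h^c)\big].
\end{equation}
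Here $\mathcal M$ is $(\cB^{-1},0)$ on the modes $|n|\le2$, and it is the solution operator of Lemma \ref{lin} on the others. By Lemma \ref{alg}(b), it maps $\cX^*$ to $\cX\times\cZ$ with norm $O(1)$ on the first group of modes and $O(\e^{-1})$ on the second. The term $\mathcal L(\chi^0,h^c)$ lies in the first group.

Consider the closed ball of radius $C_1\e^3$ in $\cX\times\cZ$. By Lemmas \ref{N1} and \ref{N2}, on this ball $N$ has Lipschitz constant $O(\e^2)$. For small $\e$ it has size at most $C\e^4$, with $C$ independent of $C_1$. So for a suitable $C_1$ the right side of (\ref{fix}) maps the ball into itself, with Lipschitz constant $O(\e)$. There is a unique fixed point. It is real, and
\begin{equation}\label{Nap}
N(\chi,h)=N_1(\chi^0,h^c)+O(\e^5)\qquad\mbox{in }\cX^* .
\end{equation}

{\em Step 2: the quadratic term.} The terms of degree three and higher in $N_1(\chi^0,h^c)$ are $O(\e^6)$. The quadratic terms involve only the modes $|n|\le4$. Any of them that contains a derivative in $x$ or $t$, whether on $\chi^0$, on $\tilde h^c$ or on the test function, is therefore $O(\e^5)$. This includes all the inertial terms. With the same error we may replace $\tilde h^c$ by $zh^c$.

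What remains of the difference of the two sides of (\ref{weak}) is
\[
\int_0^1\frac{\chi^0_{zz}\,\bar\varphi''}{(1+h^c)^3}\,dz-\frac{2h^c\,\bar\varphi'(1)}{1+h^c}
=\big(-4(h^c)^2+O(\e^6)\big)\,\bar\varphi'(1).
\]
With (\ref{Nap}), this gives $N(\chi,h)=4(h^c)^2\ell_1+O(\e^5)$.

{\em Step 3: the critical modes.} For $n=1,2$, equation (\ref{LN}) now gives
\[
\chi_n(1)=(q-ik\Gamma_nm)h_n+2q\,\big((h^c)^2\big)_n+O(\e^5)\qquad\mbox{in }M^r,
\]
where $q$ and $m$ act as multipliers in $t$. By (\ref{q}), setting $\omega=0$ in them produces an error of at most $C\nu\e^2=O(\e^5)$ in $M^r$, because $\ba$ is bounded in $M^{r+1}$. Also $q(k,0)=1+O(\e)$.

The equations that remain to be solved are (\ref{kin}) for $n=1,2$, since the one for $n=0$ is trivial. They become
\[
\p_th_n=\lambda_nh_n-2ik\big((h^c)^2\big)_n+O(\e^6).
\]
As $4\e\kappa=\nu$, the quadratic terms equal $-\nu\kappa\bar AB$ for $n=1$ and $-i\nu\kappa A^2$ for $n=2$. Dividing by $\nu\kappa$, which is of order $\e^5$, and using (\ref{lam}), we arrive at
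\[
\dot\ba=f(\ba)+G[\ba],\qquad \|G[\ba]\|_{M^r}\le C\e .
\]
Here $G[\ba]$ is an explicit linear expression in $\chi_1(1)$ and $\chi_2(1)$, plus a polynomial in $\ba$ and $\bar\ba$.

By uniqueness in Step 1, $G$ commutes with translations. To prove continuity, let $\ba^{(i)}\to\ba$ in $\mathcal D$. For fixed $\e$, the corresponding $h^{(i)}$ and $\chi^{(i)}$ have $r$ uniformly bounded derivatives in $x$ and $t$, those of $\chi^{(i)}$ having values in $H^2(0,1)$. Along a subsequence they converge locally, together with their derivatives of low order in $x$ and $t$. For $\chi^{(i)}$ the convergence is strong in $H^1(0,1)$ and weak in $H^2(0,1)$.

Equation (\ref{weak}) is linear in $\chi_{zz}$, so it passes to the limit, and so does (\ref{kin}) for $|n|\ge3$. By Lemma \ref{alg}(c), the limit lies in the ball of Step 1. It is therefore the solution belonging to $\ba$. Hence $G[\ba^{(i)}]\to G[\ba]$ locally uniformly.

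{\em Step 4: conclusion.} For small $\e$, Proposition \ref{horse} applies. For each admissible sequence it provides a solution of (\ref{weak}) and (\ref{kin}) on the whole time axis.

In the variables $(x,z)$, the interior equation contained in (\ref{weak}) is of fourth order, and the coefficient of $\p_z^4\chi$ is positive and bounded away from zero. Solving for that term gains one derivative in $z$ at the cost of at most four in $x$ and $t$. Since $r=20$, three such steps bound $\chi$ in $C^4$, uniformly in time and in the sequence. We thus have classical solutions of (\ref{ns})--(\ref{el}), the pressure being recovered from (\ref{weak}), and (iii) of Definition \ref{def} follows from the Arzel\`a-Ascoli theorem.

Finally, $h_1=\kappa A$, $h_2=-i\kappa B$ and $h=h^c+O(\e^3)$. Translations in $x$ act on $(A,B)$ as rotations. So (i) and (ii) follow from Proposition \ref{horse}, with $t_m=\tau_m/\nu$. \qed

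\section{Summary}

We have shown that a uniform electric field can make a falling film chaotic at any sufficiently small Reynolds number, including zero. The result holds for the full free-surface Navier-Stokes equations and for the nonlocal Kuramoto-Sivashinsky equation with weak dispersion. In both, the second harmonic grows slowly and gives up its energy to the fundamental in a burst. A burst of height $\rho$ is followed by one of height close to $F(\rho)$, and the folding of $F$ produces the symbolic dynamics.

The theorems have three limits. They concern Reynolds numbers below the critical one, that is, the minus sign in (\ref{ks}). With the plus sign, which is the case treated in \cite{DE}, there is only one positive neutral wave number and our construction is not available. For the same reason the proof needs the electric field. Lastly, the chaotic set is invariant, but we have not shown that it attracts an open set of initial data.

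\end{document}
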